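\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\title{Free solvable groups are permutation stable,\\ but not all metabelian groups are}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}
\maketitle

\begin{abstract}
We prove that free solvable groups of every derived length, and more generally free polynilpotent groups, of finite or countable rank are permutation stable. This extends Ishikura's theorem on free metabelian groups. We also answer negatively the question of Levit and Lubotzky which motivated that theorem: there is a finitely generated metabelian group which is not permutation stable. It is abelian-by-$\Z^3$, and it is not Hilbert-Schmidt stable either. In contrast, finitely generated abelian-by-cyclic groups are permutation stable.
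\end{abstract}

\section{Introduction}

A group is permutation stable if its approximate actions on finite sets can be corrected to true actions. This paper studies which solvable groups have this property.

\begin{dfn}
For $\sigma,\tau\in\Sym(n)$, let $d_{\rm H}(\sigma,\tau)$ be the proportion of points at which $\sigma$ and $\tau$ differ. A countable group $G$ is \textit{permutation stable}, or \textit{P-stable}, if the following holds. Whenever maps $\phi_n:G\to\Sym(n)$ satisfy $d_{\rm H}(\phi_n(gh),\phi_n(g)\phi_n(h))\to0$ for all $g,h\in G$, there are homomorphisms $\psi_n:G\to\Sym(n)$ with $d_{\rm H}(\phi_n(g),\psi_n(g))\to0$ for all $g\in G$.
\end{dfn}

Let $F^{(m)}$ be the $m$-th derived subgroup of a free group $F$. The groups $F/F^{(m)}$ are the \textit{free solvable groups}. Ishikura \cite{I23} proved that $F/F^{(2)}$ is P-stable. Our first result removes the restriction on the derived length.

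\begin{thm}\label{solv}
Finitely generated free solvable groups of any derived length are P-stable.
\end{thm}

We prove a wider statement, which is better suited to induction. A \textit{polynilpotent operator of length $m\geq0$} is a composition $V=V_m\circ\cdots\circ V_1$, where $V_i(T)$ is the verbal subgroup of the group $T$ with respect to a variety of nilpotent groups. For instance, $V_i(T)$ may be $[T,T]$, $[T,T]T^n$ or $\gamma_{c+1}(T)$. For $m=0$ we set $V(T)=T$.

\begin{thm}\label{main}
Let $F$ be a finitely generated free group, $T\trianglelefteq F$ a normal subgroup with $F/T$ virtually polycyclic, and $V$ a polynilpotent operator. Then $F/V(T)$ is P-stable.
\end{thm}

The case $T=F$ contains Theorem \ref{solv} and covers all finitely generated free polynilpotent groups. In this case the rank may also be infinite.

\begin{cor}\label{count}
If $F$ is a countable free group and $V$ is a polynilpotent operator, then $F/V(F)$ is P-stable.
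\end{cor}

P-stability was proved for finite groups in \cite{GR09} and for finitely generated abelian groups in \cite{AP15}. An amenable P-stable group is residually finite \cite{GR09}, so our result strengthens Gruenberg's theorem that free polynilpotent groups are residually finite \cite{G57}. Later work on amenable groups, including ours, rests on the following criterion. The terms are defined in Section \ref{prel}.

\begin{thm}[{\cite[Theorem 1.3]{BLT19}}]\label{blt}
A finitely generated amenable group is P-stable exactly when all its invariant random subgroups are co-sofic.
\end{thm}

In \cite{BLT19} this is applied to show that virtually polycyclic groups are P-stable (the case $m=0$ of Theorem \ref{main}), and that Abels' group, which has derived length three, is not. Levit and Lubotzky \cite{LL22} proved that the lamplighter group is P-stable and asked whether every finitely generated metabelian group is. Ishikura's theorem is a partial answer to this question. We show that the full answer is negative.

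Define surjections $\pi_1,\dots,\pi_5:\Z^3\to\Z^2$ by letting them send $(x,y,z)$ to
\begin{equation}\label{proj}
(x,y),\qquad (z,y),\qquad (x+z,y),\qquad (x,z),\qquad (x,y+z),
\end{equation}
respectively. Let $\Z^3$ act on $X=\{1,\dots,5\}\times\Z^2$ by $p\cdot(i,q)=(i,q+\pi_i(p))$.

\begin{thm}\label{counter}
The finitely generated metabelian group $W=\Z^3\ltimes\bigoplus_X\Z$ is not P-stable. It is not Hilbert-Schmidt stable either.
\end{thm}

No such example has a cyclic group in place of $\Z^3$.

\begin{thm}\label{cyc}
Every finitely generated abelian-by-cyclic group is P-stable.
\end{thm}

We do not settle the abelian-by-$\Z^2$ case, nor whether a finitely presented metabelian group can fail to be P-stable.

\begin{rmk}
Theorem \ref{counter} contradicts \cite[Theorem 1.4]{LL22} in the generality in which it is stated there and quoted in \cite{I23}. That statement asserts that $Q\ltimes\bigoplus_XB$ is P-stable for all finitely generated abelian groups $Q,B$ and all $Q$-sets $X$ with finitely many orbits. We do not identify the faulty step of its proof, but Remark \ref{box} describes what goes wrong when one tries to build periodic approximations from F{\o}lner boxes. Our example depends on having orbits with different stabilizers, and it says nothing against ordinary wreath products. Our proofs use no result of \cite{LL22}.
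\end{rmk}

\begin{rmk}
Hilbert-Schmidt stability is defined like P-stability, with unitary groups and the normalized Hilbert-Schmidt norm. The second assertion of Theorem \ref{counter} answers the question of Levit and Vigdorovich \cite{LV22} whether all finitely generated metabelian groups have this property. The Hilbert-Schmidt analogue of Theorem \ref{cyc} is due to Yaari \cite{Y25}.
\end{rmk}

The proof of Theorem \ref{main} has two parts. First we show that an invariant random subgroup $H$ contains $V(T_0)$ for some finite index subgroup $T_0$ of $HT$. This develops the finiteness phenomenon for metabelian groups found in \cite[Proposition 5.3]{LL22}. Then we cut the Cayley graph of a polycyclic quotient into F{\o}lner tiles, which lowers the length of $V$ by one. The use of Weiss's tilings in this subject comes from \cite{LL22}. Since we work in the free group, the analysis of the commutator subgroup carried out in \cite{I23} is not needed.

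For Theorem \ref{counter} we construct an invariant measure on a shift space over $X$ which is not a limit of periodic measures. The relevance of such measures to stability was observed in \cite{LV22,ES23}. We write down local rules which are satisfied by the function $m\sqrt2\{n\sqrt2\}$ of $(m,n)$. The linearity test of \cite{BLR93} then shows that a periodic configuration which nearly satisfies them yields a rational square root of $2$. Related ideas occur in the theory of exact tilings: constraints along several directions in \cite{GT24}, and quadratic irrational slopes forced by periodicities in \cite{BF15}.

\textbf{Organization of the paper.} Section \ref{prel} collects facts on co-soficity. Section \ref{cores} studies normal cores of invariant random subgroups, and Section \ref{mains} proves Theorem \ref{main} and Corollary \ref{count}. The local rules are analyzed in Section \ref{rules}, which is independent of Sections \ref{cores} and \ref{mains}. Theorems \ref{counter} and \ref{cyc} are proved in Sections \ref{counters} and \ref{cycs}.

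\section{Co-sofic invariant random subgroups}\label{prel}

We write $h^g=g^{-1}hg$ and $[h,g]=h^{-1}h^g$.

\begin{dfn}
Let $G$ be a countable group and $\Sub(G)\subset 2^G$ the compact space of its subgroups. An \textit{invariant random subgroup} (\textit{IRS}) of $G$ is a conjugation-invariant Borel probability measure on $\Sub(G)$. For $M\trianglelefteq G$, an IRS is \textit{co-sofic over $M$} if it is a weak* limit of IRSs concentrated on finite index subgroups containing $M$. It is \textit{co-sofic} if this holds for $M=1$.
\end{dfn}

If $G_1\leq G$ has finite index and $\nu$ is an IRS of $G_1$, let $\Ind_{G_1}^G\nu$ be the average of the $G$-conjugates of $\nu$. It is an IRS of $G$. If $\rho:G\to E$ is a homomorphism and $\nu$ is an IRS of $E$, let $\rho^*\nu$ be the image of $\nu$ under the continuous map $H\mapsto\rho^{-1}(H)$. Both operations are continuous in $\nu$ and preserve the property of having finite index almost surely. This gives the following.

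\begin{lem}\label{basic}
Let $M\trianglelefteq G$.
\begin{enumerate}
\item Co-soficity over $M$ is preserved by limits and by countable convex combinations. It follows from co-soficity over any larger normal subgroup.
\item If $M\leq G_1\leq G$, $[G:G_1]<\infty$ and an IRS $\nu$ of $G_1$ is co-sofic over $M$, then so is $\Ind_{G_1}^G\nu$.
\item If $\rho:G\to E$ is a homomorphism, $\rho(M)\leq M_1\trianglelefteq E$ and $\nu$ is co-sofic over $M_1$, then $\rho^*\nu$ is co-sofic over $M$.
\end{enumerate}
\end{lem}

A polynilpotent operator $V$ preserves inclusions and satisfies $\rho(V(T))=V(\rho(T))$ for every homomorphism $\rho$. A virtually polycyclic group is amenable and residually finite, has only countably many subgroups, and is finite if it is periodic. We also need a theorem of Weiss.

\begin{thm}[{\cite{W01}; see also \cite[Section 5]{DS07}}]\label{weiss}
A countable residually finite amenable group $P$ has finite index normal subgroups $P_n$ with transversals $B_n$ such that $|B_nq\,\triangle\,B_n|/|B_n|\to0$ for every $q\in P$.
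\end{thm}

If $1\neq q\in P_n$, then $B_nq\cap B_n=\emptyset$. So each $q\neq1$ lies in only finitely many $P_n$.

\section{Normal cores of invariant random subgroups}\label{cores}

For $H\leq G$ and $A\trianglelefteq G$, set $H_A=\bigcap_{a\in A}H^a$. This is a normal subgroup of $HA$. We will show that $H/H_A$ is periodic when $A$ is nilpotent and $H$ is an IRS.

\begin{lem}\label{poly}
For every integer $j\geq0$ and every $\delta\in(0,1]$ there is a positive integer $k=k(j,\delta)$ with the following property. Let $A$ be a group with a left invariant mean $\lambda$, and let $I\subset\Z[A]$ be the augmentation ideal. Let $Y$ be a right $\Z[A]$-module, $Y_0\leq Y$ an additive subgroup, and $y\in Y$ an element with $yI^j=0$. If $S=\{a\in A\mid ya\in Y_0\}$ satisfies $\lambda(S)\geq\delta$, then $kya\in Y_0$ for all $a\in A$.
\end{lem}

\begin{proof}
We use induction on $j$. If $j=0$, then $y=0$. Let $j\geq1$. After factoring out $\bigcap_aY_0a$, we may assume that $Y_0$ contains no nonzero submodule. Set $r=\lceil2/\delta\rceil$ and $k'=k(j-1,r^{-2})$.

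Let $b\in A$. The sets $b^{-i}S$ with $0\leq i<r$ have total mass at least $2$, so two of them intersect in a set of mass at least $r^{-2}$. Thus $\lambda(S\cap b^{-i}S)\geq r^{-2}$ for some $1\leq i<r$. For $a$ in this intersection we have $y(b^i-1)a\in Y_0$. The induction hypothesis applied to $y(b^i-1)$ gives $k'y(b^i-1)=0$.

In $\Z[s]$ we have $s^i-1\equiv i(s-1)$ modulo $(s-1)^2$. Iterating, we see that $i^j(s-1)$ lies in the ideal generated by $s^i-1$ and $(s-1)^j$. Hence $k=k'(r!)^j$ satisfies $ky(b-1)=0$ for every $b\in A$. So $ky$ is fixed by $A$, and it lies in $Y_0$ because $S\neq\emptyset$.
\end{proof}

\begin{lem}\label{power}
Let $A\trianglelefteq G$ be nilpotent and $h\in H\leq G$. Suppose that $S=\{a\in A\mid h^a\in H\}$ has positive mass for some left invariant mean $\lambda$ on $A$. Then $H_A$ contains a positive power of $h$.
\end{lem}

\begin{proof}
We use induction on the class $c$ of $A$, the case $c=0$ being trivial. We may assume $G=HA$. We may also replace $h$ by a power at any time, since this only enlarges $S$. The subgroup $Z=\gamma_c(A)$ is central in $A$ and normal in $G$. Hence $H\cap Z$ is normal in $G$, and after factoring it out we may assume $H\cap Z=1$.

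First we show that a power of $h$ centralizes $Z$. Given more than $1/\lambda(S)$ elements $z_i\in Z$, two of the sets $z_iS$ intersect. So for some $z=z_i^{-1}z_j$ with $i\neq j$ there is $a\in S$ with $za\in S$. Then
\[
[h,z]=[h,z]^a=(h^a)^{-1}h^{za}\in H\cap Z=1 .
\]
Thus the centralizer of $h$ in $Z$ has finite index, and $D=\{[h,z]\mid z\in Z\}$ is a finite $h$-invariant subgroup. Some power $h^n$ acts trivially on both $D$ and $Z/D$, and then $h^{n|D|}$ centralizes $Z$.

By the induction hypothesis for $G/Z$, a power of $h$ lies in $(HZ)_A$. We may therefore assume that $h$ lies in
\[
K=(HZ)_A\cap C_G(Z)\trianglelefteq G .
\]
Since $Z\leq K\leq HZ$ and $Z$ is central in $K$, we have $K=(K\cap H)\times Z$, and so $K'\leq H$. Regard $Y=K/K'$ as a $\Z[A]$-module by conjugation. It satisfies $YI^{c+1}=0$ because $[K,A]\leq A$. Lemma \ref{poly} with $Y_0=(K\cap H)/K'$ and $y=hK'$ gives $k\geq1$ such that $(h^k)^a\in H$ for all $a\in A$.
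\end{proof}

\begin{prop}\label{periodic}
Let $\mu$ be an IRS of a countable group $G$ and let $A\trianglelefteq G$ be nilpotent. Then $H/H_A$ is periodic for $\mu$-a.e.\ $H$.
\end{prop}

\begin{proof}
Fix $h\in G$ and set $E=\{H\mid h\in H\}$. Let $(\Phi_n)$ be a left F{\o}lner sequence of $A$. By the mean ergodic theorem, the functions
\[
H\mapsto\frac{|\{a\in\Phi_n\mid h^a\in H\}|}{|\Phi_n|}=\frac1{|\Phi_n|}\sum_{a\in\Phi_n}1_E(aHa^{-1})
\]
converge in $L^2(\mu)$ to the conditional expectation of $1_E$ on the $A$-invariant sets. This limit is positive a.e.\ on $E$. Pass to a subsequence which converges a.e., and let $\lambda$ be a cluster point of the uniform means on its terms. Then Lemma \ref{power} applies to a.e.\ $H\in E$. Since $G$ is countable, the proposition follows.
\end{proof}

\begin{prop}\label{key}
Let $G$ be a countable group, $T\trianglelefteq G$ with $G/T$ virtually polycyclic, and $V$ a polynilpotent operator with $V(T)=1$. Let $\mu$ be an IRS of $G$. Then for $\mu$-a.e.\ $H$ there is a subgroup $T_0$ such that
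\[
T\leq T_0\leq HT,\qquad [HT:T_0]<\infty,\qquad V(T_0)\leq H .
\]
\end{prop}

\begin{proof}
We use induction on the length $m$ of $V$. If $m=0$, then $T=1$ and we take $T_0=H$. Otherwise write $V=V_m\circ U$ and set $A=U(T)$. Then $A\trianglelefteq G$ and $V_m(A)=1$, so $A$ is nilpotent.

The map $H\mapsto H_AA/A$ is Borel and equivariant, so it sends $\mu$ to an IRS of $G/A$. By the induction hypothesis, for a.e.\ $H$ there is a finite index subgroup $T_0$ of $H_AT$ with $T\leq T_0$ and $U(T_0)\leq H_AA$. The group $H_AA/H_A$ is a quotient of $A$, and hence
\[
V(T_0)\leq V_m(H_AA)\leq H_A\leq H .
\]
Finally, $HT/H_AT$ is virtually polycyclic, and it is periodic by Proposition \ref{periodic}. So it is finite.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mains}

The group $F/V(T)$ is finitely generated and virtually solvable, hence amenable. By Theorem \ref{blt}, it is enough to prove the following statement for all $m\geq0$.

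\begin{itemize}
\item[$(\mathrm{S}_m)$] Let $F,T,V$ be as in Theorem \ref{main}, with $V$ of length $m$. Every IRS of $F$ concentrated on subgroups containing $V(T)$ is co-sofic over $V(T)$.
\end{itemize}
Let $(\mathrm{S}_m^{\rm fin})$ be the special case in which $F/T$ is finite.

\subsection{Cutting along F{\o}lner tiles}

\begin{lem}\label{cut}
Assume $(\mathrm{S}_m^{\rm fin})$, and let $F,T,V$ be as in $(\mathrm{S}_m)$. Suppose that $F/T=R\times P$ with $R$ finite, and let $L\leq F$ be the preimage of $R$. Then every IRS $\mu$ of $F$ concentrated on $\{H\mid V(T)\leq H\leq L\}$ is co-sofic over $V(T)$.
\end{lem}

\begin{proof}
Let $\tau:F\to R$ and $\sigma:F\to P$ be the two projections, so that $L=\ker\sigma$. For $p\in P$ choose $\widehat p\in F$ with $\sigma(\widehat p)=p$ and $\tau(\widehat p)=1$. Take $P_n$ and $B_n$ from Theorem \ref{weiss}, and set $F_n=\sigma^{-1}(P_n)$.

Fix $n$. For $p\in B_n$ and $g\in F$, let $p\cdot g$ be the element of $B_n$ congruent to $p\sigma(g)$ modulo $P_n$. This is a transitive right action with kernel $F_n$. As $F$ is free, there is a unique map $c:B_n\times F\to L$ such that
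\[
c(p,gh)=c(p,g)\,c(p\cdot g,h)\qquad\text{and}\qquad c(p,s)=\widehat p\,s\,\big(\widehat{p\sigma(s)}\big)^{-1}
\]
for all $g,h\in F$ and all $s$ in a fixed basis of $F$. Here $p\sigma(s)$ is not reduced modulo $P_n$. We have $\tau(c(p,g))=\tau(g)$ for all $g$, since this holds on the basis. For each $p\in B_n$, the map $\rho_p=c(p,\cdot)|_{F_n}$ is a homomorphism $F_n\to L$ which sends $T$ into $T$. Set $\nu_p=\rho_p^*\mu$.

We claim that $\nu_p$ is co-sofic over $V(T)$. The group $E=\rho_p(F_n)$ is finitely generated and free, and $E\cap T$ has finite index in it because $E\leq L$. If $H$ has law $\mu$, then $H\cap E$ is an IRS of $E$ containing $V(E\cap T)$. It is co-sofic over $V(E\cap T)$ by $(\mathrm{S}_m^{\rm fin})$. Since $\rho_p(V(T))\leq V(E\cap T)$, the claim follows from Lemma \ref{basic} (iii).

For $g\in F$ and $x\in F_n$ we have $\rho_p(gxg^{-1})=c(p,g)\rho_{p\cdot g}(x)c(p,g)^{-1}$. Hence $\rho_p^{-1}(H)^g=\rho_{p\cdot g}^{-1}(H^{c(p,g)})$, and conjugation by $g$ carries $\nu_p$ to $\nu_{p\cdot g}$. Therefore
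\[
\mu_n:=\frac1{|B_n|}\sum_{p\in B_n}\nu_p
\]
equals $\Ind_{F_n}^F\nu_p$ for any $p$, and it is co-sofic over $V(T)$ by Lemma \ref{basic} (ii).

It remains to show that $\mu_n\to\mu$. Let $\Phi\subset F$ be finite. For large $n$, no element of $\Phi\setminus L$ lies in $F_n$. Such elements then lie in neither $H$ nor $\rho_p^{-1}(H)$. Call $p\in B_n$ \textit{interior} if $p\sigma(w)\in B_n$ for every initial segment $w$ of the reduced word of each element of $\Phi$. The proportion of interior points tends to $1$. If $p$ is interior and $g\in\Phi\cap L$, the product defining $c(p,g)$ telescopes to $\widehat p\,g\,\widehat p^{\,-1}$. Thus
\[
\rho_p^{-1}(H)\cap\Phi=H^{\widehat p}\cap\Phi ,
\]
and the right-hand side has the same law as $H\cap\Phi$.
\end{proof}

\subsection{The induction}

The statement $(\mathrm{S}_0^{\rm fin})$ is trivial. Next, $(\mathrm{S}_{m-1})$ implies $(\mathrm{S}_m^{\rm fin})$. Indeed, if $F/T$ is finite, then $F/V_1(T)$ is finitely generated and virtually nilpotent, hence virtually polycyclic. So we can apply $(\mathrm{S}_{m-1})$ to the subgroup $V_1(T)$ and the operator $V_m\circ\cdots\circ V_2$. The next lemma therefore completes the proof of Theorem \ref{main}.

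\begin{lem}
The statement $(\mathrm{S}_m^{\rm fin})$ implies $(\mathrm{S}_m)$.
\end{lem}

\begin{proof}
Let $\mu$ be as in $(\mathrm{S}_m)$. For a group $L$, let $L^n$ be the subgroup generated by all $n$-th powers. Every finite index subgroup of $L$ contains some $L^n$. So by Proposition \ref{key} applied to $F/V(T)$, for a.e.\ $H$ there is a least $n(H)\geq1$ with $V\big((HT)^{n(H)}T\big)\leq H$.

The map $H\mapsto(HT,n(H))$ is Borel and equivariant, and it takes countably many values. Let $(L,n)$ be a value of positive probability. It has a finite orbit, so the normalizer $F_1$ of $L$ has finite index in $F$. Conditioning $\mu$ on this value gives an IRS $\nu$ of $F_1$. The measure $\mu$ is a countable convex combination of measures of the form $\Ind_{F_1}^F\nu$, so it suffices to treat one of them.

Set $T_1=L^nT\trianglelefteq F_1$. Then $R=L/T_1$ is a finite normal subgroup of the virtually polycyclic group $F_1/T_1$. By residual finiteness there is a finite index normal subgroup $P$ of $F_1/T_1$ with $P\cap R=1$. Let $F_2\leq F_1$ be the preimage of $RP=R\times P$. The measure $\nu$ is an IRS of $F_2$ concentrated on $\{H\mid V(T_1)\leq H\leq L\}$. By Lemma \ref{cut} it is co-sofic over $V(T_1)$, and hence over $V(T)$. By Lemma \ref{basic} (ii), $\Ind_{F_1}^F\nu=\Ind_{F_2}^F\nu$ is co-sofic over $V(T)$.
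\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
By \cite[Lemma 6.1]{I23}, a countable group which is an increasing union of P-stable retracts is P-stable. If $F$ has infinite rank, the images in $F/V(F)$ of the first $k$ free generators generate a retract. It is isomorphic to $E/V(E)$ with $E$ free of rank $k$, so it is P-stable by Theorem \ref{main}.
\end{proof}

\section{Local rules without approximate periodic solutions}\label{rules}

Let $\T=\mathbb{R}/\Z$, and let $\|t\|$ be the distance from $t\in\T$ to $0$. Set $\alpha=\sqrt2$ and $\Omega=\T\times[0,1]\times\T$. The group $\Z^3$ acts on $\Omega^X$ by $(p\omega)(\xi)=\omega(p\cdot\xi)$. We write a configuration $\omega\in\Omega^X$ as
\[
\omega(i,q)=(a_i(q),b_i(q),u_i(q))\qquad(1\leq i\leq5,\ q\in\Z^2).
\]

\begin{dfn}
The \textit{rules at $p=(x,y,z)\in\Z^3$} are the following ten equations, with parameters $\kappa\in\{0,1\}$ and $\ell\in\{1,2\}$. A function with index $i$ and no argument is evaluated at $\pi_i(p)$; see (\ref{proj}).
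\begin{gather}
a_1=a_4,\qquad b_1=b_2,\qquad a_2=b_4, \tag{R1}\\
a_1+a_2=a_3,\qquad u_1+u_2=u_3, \tag{R2}\\
b_1+b_4-b_5=\kappa,\qquad u_1+u_4-u_5=\kappa a_1, \tag{R3}\\
u_1(x+1,y)-u_1=\alpha b_1, \tag{R4}\\
b_1(x,y+1)-b_1=\alpha-\ell,\qquad u_1(x,y+1)-u_1=-\ell a_1. \tag{R5}
\end{gather}
Equations containing some $a_i$ or $u_i$ are read in $\T$, and the others in $\mathbb{R}$. The \textit{defect} $D(\omega)$ is the sum of the squared errors in the rules at $0$, minimized over $\kappa$ and $\ell$.
\end{dfn}

The function $D$ is continuous, and $D(p\omega)$ is the corresponding quantity for the rules at $p$.

\begin{lem}\label{model}
There is $\omega\in\Omega^X$ with $D(p\omega)=0$ for all $p\in\Z^3$.
\end{lem}

\begin{proof}
Let $\{\cdot\}$ denote the fractional part. For every $i$, set
\[
a_i(m,n)=m\alpha,\qquad b_i(m,n)=\{n\alpha\},\qquad u_i(m,n)=m\alpha\{n\alpha\}.
\]
Then (R1), (R2) and (R4) are clear, and (R3) holds with $\kappa=\{y\alpha\}+\{z\alpha\}-\{(y+z)\alpha\}$. Rule (R5) holds with $\ell=\lfloor(y+1)\alpha\rfloor-\lfloor y\alpha\rfloor$, since $x\alpha(\alpha-\ell)=2x-\ell x\alpha$.
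\end{proof}

The rest of this section proves the following.

\begin{prop}\label{gap}
There is $\epsilon_0>0$ such that the average of $D$ over every finite $\Z^3$-orbit in $\Omega^X$ is at least $\epsilon_0$.
\end{prop}

We need two standard facts. The second is the linearity test of \cite{BLR93}, with the Fourier-analytic proof of \cite{BCHKS96}.

\begin{lem}\label{fourier}
Let $C=\Z/M\Z$ and $C^*=\frac1M\Z/\Z\subset\T$. Let $x,z$ be independent and uniform in $C$.
\begin{enumerate}
\item If a random pair $(\theta,\eta)\in C^*\times\T$ is independent of $x$, then $\mathbb{P}(\theta\neq0)\leq20\,\E\|\theta x+\eta\|^2$.
\item For all $f,g,h:C\to\T$ there are $\theta\in C^*$ and $\eta\in\T$ with
\[
\E\|f(x)-\theta x-\eta\|^2\leq3\,\E\|f(x)+g(z)-h(x+z)\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Set $e(t)=e^{2\pi it}$, so that $4\|t\|\leq|e(t)-1|\leq2\pi\|t\|$. For fixed $\theta\neq0$ and $\eta$ we have $\E|e(\theta x+\eta)-1|^2=2$. This gives (i), as $2\pi^2<20$.

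For (ii), let $\widehat f,\widehat g,\widehat h$ be the normalized Fourier transforms of $e(f),e(g),e(h)$, and set $\zeta=f(x)+g(z)-h(x+z)$. By the Cauchy-Schwarz inequality and Parseval's identity,
\[
|\E\,e(\zeta)|=\Big|\sum_{\theta\in C^*}\widehat f(\theta)\widehat g(\theta)\overline{\widehat h(\theta)}\Big|\leq\max_\theta|\widehat f(\theta)| .
\]
Choose $\theta$ attaining the maximum and $\eta$ with $\widehat f(\theta)=|\widehat f(\theta)|e(\eta)$. Then
\[
\E|e(f(x)-\theta x-\eta)-1|^2=2-2|\widehat f(\theta)|\leq\E|e(\zeta)-1|^2 .
\]
This gives (ii), as $(\pi/2)^2<3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Suppose that $\omega$ is fixed by $M\Z^3$ and that the average of $D$ over its orbit is at most $\epsilon$. All of $a_i,b_i,u_i$ are then functions on $C^2$, where $C=\Z/M\Z$. Let $x,y,z,y'$ be independent and uniform in $C$.

For random variables in $\mathbb{R}$ or $\T$, write $\xi\approx\xi'$ if their mean squared distance is $O(\epsilon)$. Say that an event is \textit{likely} if its probability is $1-O(\epsilon)$. All implied constants are absolute. In particular, they do not depend on $M$ or on the integer $k$ below. With $\kappa$ and $\ell$ chosen optimally at each point, the ten rules at $(x,y,z)$ hold with $\approx$ in place of $=$. We use three simple observations.
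\begin{itemize}
\item If two integer-valued variables satisfy $\xi\approx\xi'$, then $\xi=\xi'$ is likely.
\item If $\xi=\xi'$ is likely for two $\T$-valued variables, then $\xi\approx\xi'$.
\item If $f(v,w)\approx g(v,w')$ with $v,w,w'$ independent, then both sides are $\approx$ a function of $v$ alone. To see this, freeze $w'$ at a suitable value.
\end{itemize}

\textbf{Step 1: a rational frequency $\beta$.} By (R1) there are $a,d:C\to\T$ and $b:C\to[0,1]$ with
\[
a_1\approx a(x),\qquad b_1\approx b(y),\qquad a_2\approx b_4\approx d(z),
\]
the last relation being in $\T$. By (R2) we have $a(x)+d(z)\approx a_3(x+z,y)$. Freezing $y$ and applying Lemma \ref{fourier} (ii), we get $d(z)\approx\beta z+\gamma_0$ for some $\beta\in C^*$ and $\gamma_0\in\T$. Now (R2) and (R3) give, in $\T$,
\begin{align*}
a(x)-\beta x&\approx a_3(x+z,y)-\beta(x+z)-\gamma_0,\\
b(y)-\beta y&\approx b_5(x,y+z)-\beta(y+z)-\gamma_0 .
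\end{align*}
In each line the two sides are independent. So $a(x)\approx\beta x+\gamma$ and $b(y)\approx\beta y+\gamma'$ in $\T$ for some constants $\gamma,\gamma'$. Let $\tilde b(y)\in[-1/2,3/2]$ be a real number congruent to $\beta y+\gamma'$ which is nearest to $b(y)$. Then
\begin{equation}\label{ab}
a_1\approx\beta x+\gamma\ \text{ in }\T,\qquad b_1\approx\tilde b(y)\ \text{ in }\mathbb{R}.
\end{equation}

By (R5) we have $\tilde b(y+1)-\tilde b(y)\approx\alpha-\ell$. Reducing modulo $1$ gives $\|\beta-\alpha\|^2=O(\epsilon)$. From now on we regard $\beta$ as an element of $\frac1M\Z$ with
\begin{equation}\label{beta}
|\beta-\alpha|^2=O(\epsilon).
\end{equation}
Then $\tilde\ell(y):=\beta-\tilde b(y+1)+\tilde b(y)$ is an integer, and $\ell=\tilde\ell(y)$ is likely.

\textbf{Step 2: a small function $\psi$.} Apply Lemma \ref{fourier} (ii) to the second equation of (R2), separately for each value of $y$. We obtain $\theta:C\to C^*$ and $\eta:C\to\T$ with
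\begin{equation}\label{u}
u_1(x,y)\approx\theta(y)x+\eta(y).
\end{equation}
Define $\psi(y)=\theta(y)-\beta\tilde b(y)\in\T$. Rule (R4) gives $\theta(y)\approx\alpha\tilde b(y)$. So by (\ref{beta}),
\begin{equation}\label{small}
\psi(y)\approx0 .
\end{equation}

\textbf{Step 3: the unit increment of $\psi$.} Substituting (\ref{ab}) and (\ref{u}) into the second equation of (R5) gives
\[
\big(\theta(y+1)-\theta(y)+\tilde\ell(y)\beta\big)x+\big(\eta(y+1)-\eta(y)+\tilde\ell(y)\gamma\big)\approx0 .
\]
By Lemma \ref{fourier} (i), the exact equality $\theta(y+1)-\theta(y)=-\tilde\ell(y)\beta$ is likely. Since $\tilde b(y+1)-\tilde b(y)=\beta-\tilde\ell(y)$, the following exact equality in $\T$ is likely:
\begin{equation}\label{unit}
\psi(y+1)-\psi(y)=-\beta^2 .
\end{equation}

\textbf{Step 4: long increments of $\psi$.} Fix $k\in\Z$. For a function $f$ on $C$, write
\[
\square f=f(y+k)-f(y)-f(y'+k)+f(y').
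\]
Set $z'=y+z-y'$. Each of the four points
\[
(x,y+k,z),\qquad(x,y,z),\qquad(x,y'+k,z'),\qquad(x,y',z')
\]
is uniform in $C^3$. Add the rules (R3) at these points with signs $+,-,-,+$. All terms with index $4$ or $5$ cancel. Let $j$ be the signed sum of the four values of $\kappa$. By (\ref{ab}) and (\ref{u}),
\[
\square\tilde b\approx j,\qquad(\square\theta)x+\square\eta\approx j(\beta x+\gamma).
\]
The number $\square\tilde b$ is an integer, because $\tilde b$ is affine modulo $1$. So $j=\square\tilde b$ is likely, and
\[
(\square\theta-\beta\,\square\tilde b)x+(\square\eta-\gamma\,\square\tilde b)\approx0 .
\]
Both brackets depend only on $(y,y')$, and the first equals $\square\psi\in C^*$. By Lemma \ref{fourier} (i), $\square\psi=0$ is likely. Freezing $y'$, we find $\phi(k)\in\T$ such that the following exact equality is likely:
\begin{equation}\label{long}
\psi(y+k)-\psi(y)=\phi(k).
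\end{equation}

\textbf{Step 5: the contradiction.} Suppose that $\epsilon$ is smaller than a suitable absolute constant. Then (\ref{unit}) and, for every $k$, (\ref{long}) hold with probability greater than $3/4$. By (\ref{small}), so does $\|\psi(y)\|<1/8$. Any three translates of these events have a common point. Hence
\[
\phi(0)=0,\qquad\phi(k+1)=\phi(k)-\beta^2,\qquad\|\phi(k)\|<1/4
\]
for all $k$. Thus $\|k\beta^2\|<1/4$ for all $k$, which forces $\beta^2\in\Z$. As $\beta$ is rational, it is an integer. This contradicts (\ref{beta}) for small $\epsilon$.
\end{proof}

\begin{rmk}\label{box}
On an ordinary shift space, one approximates an invariant measure by reading a typical configuration on a large box and repeating it periodically. On $X$ this is not possible. The box $[0,M)^3$ is a transversal for $M\Z^3$, but its image under $\pi_3$ has width $2M-1$ and does not inject into $(\Z/M\Z)^2$. So the values read on the box conflict on a positive proportion of it. Proposition \ref{gap} shows that no other construction avoids this difficulty.
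\end{rmk}

\section{Proof of Theorem \ref{counter}}\label{counters}

Write $N=\bigoplus_{\xi\in X}\Z e_\xi\trianglelefteq W$. Round the values of the configuration in Lemma \ref{model} to a sufficiently fine finite set $\Sigma=\{\sigma_1,\dots,\sigma_r\}\subset\Omega$. We obtain a configuration in $\Sigma^X$ on whose orbit closure $D\leq\epsilon_0/2$. Since $\Z^3$ is amenable, there is an invariant probability measure $\nu$ on $\Sigma^X$ with
\begin{equation}\label{nu}
\int D\,d\nu\leq\epsilon_0/2 .
\end{equation}

For $\omega\in\Sigma^X$ with $\omega(\xi)=\sigma_{n(\xi)}$, set
\[
H_\omega=\bigoplus_{\xi\in X}n(\xi)\Z e_\xi\leq N .
\]
The map $\omega\mapsto H_\omega$ is continuous and $\Z^3$-equivariant, and $N$ normalizes each $H_\omega$. So the image $\mu$ of $\nu$ is an IRS of $W$.

Conversely, for $K\leq W$ define $\omega_K\in\Sigma^X$ by $\omega_K(\xi)=\sigma_n$. Here $n$ is the least element of $\{1,\dots,r\}$ with $ne_\xi\in K$, and $n=r$ if there is none. The map $K\mapsto\omega_K$ is continuous and $\Z^3$-equivariant, and it sends $H_\omega$ to $\omega$. If $K$ has finite index, then $\omega_K$ has a finite orbit. By Proposition \ref{gap}, every IRS $\mu'$ concentrated on finite index subgroups satisfies
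\[
\int D(\omega_K)\,d\mu'(K)\geq\epsilon_0 .
\]
This inequality passes to weak* limits, and by (\ref{nu}) it fails for $\mu$. So $\mu$ is not co-sofic, and $W$ is not P-stable by Theorem \ref{blt}.

For the second assertion we argue as in \cite{LV22,ES23}. By \cite{HS18}, if an amenable group is Hilbert-Schmidt stable, then every normalized positive definite class function on it is a pointwise limit of normalized traces of finite dimensional unitary representations. Choose distinct $t_1,\dots,t_r\in\T$ and a continuous map $g:\T\to\Omega$ with $g(t_n)=\sigma_n$. Replacing each $\sigma_n$ by $t_n$ turns $\nu$ into an invariant measure $\tilde\nu$ on $\T^X=\widehat N$. Its Fourier transform, extended by zero outside $N$, is a normalized positive definite class function on $W$.

The normalized trace of a finite dimensional unitary representation of $W$ restricts on $N$ to the Fourier transform of a finitely supported invariant probability measure on $\T^X$. So if $W$ were Hilbert-Schmidt stable, $\tilde\nu$ would be a limit of such measures. Applying $g$ in each coordinate, we would get $\int D\,d\nu\geq\epsilon_0$ from Proposition \ref{gap}. This contradicts (\ref{nu}).\qed

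\section{Abelian-by-cyclic groups}\label{cycs}

\begin{proof}[Proof of Theorem \ref{cyc}]
Virtually polycyclic groups are covered by Theorem \ref{main}, so we may assume that $G=\langle t\rangle\ltimes N$ with $N$ abelian and $t$ of infinite order. Let $\mu$ be an IRS of $G$. By Theorem \ref{blt} and Lemma \ref{basic} (i), it suffices to prove that $\mu$ is co-sofic in two cases: $H\not\leq N$ almost surely, and $H\leq N$ almost surely.

In the first case, Proposition \ref{key} shows that a.e.\ $H$ contains the commutator subgroup of $G_n=\langle t^n\rangle N$ for some $n\geq1$. So $\mu$ is a countable convex combination of IRSs pulled back from the virtually abelian groups $G/G_n'$. These are co-sofic.

Now suppose that $H\leq N$ almost surely, and let $\Phi\subset N$ be finite. It is enough to find a co-sofic IRS, concentrated on subgroups of $N$, whose intersection with $\Phi$ has the same law as $H\cap\Phi$. The $\Z[t^{\pm1}]$-module $N$ is finitely generated, hence finitely presented. Choose generators $y_1,\dots,y_r$ and an integer $w$ so that $\Phi$ and a set of defining relators are given by integer combinations of the $t^jy_i$ with $0\leq j\leq w$. Let $B_n\leq N$ be the subgroup generated by the $t^jy_i$ with $n\leq j\leq n+w$. Every translate of a relator involves only degrees at most $n+w$, or only degrees at least $n+1$. It follows that
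\begin{equation}\label{amal}
\Big(\sum_{j\leq n}B_j\Big)\cap\Big(\sum_{j>n}B_j\Big)=B_n\cap B_{n+1}.
\end{equation}

Call a sequence of subgroups $H_n\leq B_n$ $(n\in\Z)$ \textit{compatible} if $H_n\cap B_{n+1}=H_{n+1}\cap B_n$ for all $n$. Then $K=\sum_nH_n$ satisfies $K\cap B_n=H_n$. Indeed, suppose that $h_i+\dots+h_{i'}\in B_n$ with $h_j\in H_j$ and $i\leq n\leq i'$. If $i<n$, then $h_i\in B_{i+1}$ by (\ref{amal}), so $h_i\in H_{i+1}$ and the sum can be shortened. The case $i'>n$ is symmetric.

The pair $(H\cap B_0,\,t^{-1}(H\cap B_1))$ takes values in the square of the countable set $\Sub(B_0)$, and its two marginals agree. Regard its law as a measure on the edges of a directed graph. This measure is a countable convex combination of uniform measures on directed cycles. To see this, enumerate the cycles and subtract the largest possible multiple of each in turn. The remainder has equal marginals and its support contains no cycle. If it were nonzero, it would define a stationary Markov chain which never revisits a state, contrary to Poincar\'e recurrence.

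Each cycle of the decomposition, say of length $n$, gives a compatible sequence with $H_{j+n}=t^nH_j$. Its sum $K$ is normal in $G_n$. The group $G_n/K$ is finitely generated and metabelian, hence residually finite by Hall's theorem \cite{H59}. So the point mass $\delta_K$ is a co-sofic IRS of $G_n$, and $\Ind_{G_n}^G\delta_K$ is co-sofic. Under the latter measure, the intersection with $B_0$ is a uniformly chosen vertex of the cycle. Combining these measures with the weights of the cycles, we get a co-sofic IRS whose intersection with $B_0\supset\Phi$ has the same law as $H\cap B_0$.
\end{proof}

\begin{thebibliography}{BCHKS96}
\bibitem[AP15]{AP15} G. Arzhantseva and L. P\u{a}unescu, Almost commuting permutations are near commuting permutations, \textit{J. Funct. Anal.} \textbf{269} (2015), 745--757.
\bibitem[BLT19]{BLT19} O. Becker, A. Lubotzky and A. Thom, Stability and invariant random subgroups, \textit{Duke Math. J.} \textbf{168} (2019), 2207--2234.
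\bibitem[BF15]{BF15} N. B\'edaride and T. Fernique, When periodicities enforce aperiodicity, \textit{Comm. Math. Phys.} \textbf{335} (2015), 1099--1120.
\bibitem[BCHKS96]{BCHKS96} M. Bellare, D. Coppersmith, J. H{\aa}stad, M. Kiwi and M. Sudan, Linearity testing in characteristic two, \textit{IEEE Trans. Inform. Theory} \textbf{42} (1996), 1781--1795.
\bibitem[BLR93]{BLR93} M. Blum, M. Luby and R. Rubinfeld, Self-testing/correcting with applications to numerical problems, \textit{J. Comput. System Sci.} \textbf{47} (1993), 549--595.
\bibitem[DS07]{DS07} C. Deninger and K. Schmidt, Expansive algebraic actions of discrete residually finite amenable groups and their entropy, \textit{Ergodic Theory Dynam. Systems} \textbf{27} (2007), 769--786.
\bibitem[ES23]{ES23} C. Eckhardt and T. Shulman, On amenable Hilbert-Schmidt stable groups, arXiv:2207.01089.
\bibitem[GR09]{GR09} L. Glebsky and L. M. Rivera, Almost solutions of equations in permutations, \textit{Taiwanese J. Math.} \textbf{13} (2009), 493--500.
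\bibitem[GT24]{GT24} R. Greenfeld and T. Tao, A counterexample to the periodic tiling conjecture, \textit{Ann. of Math.} \textbf{200} (2024), 301--363.
\bibitem[G57]{G57} K. W. Gruenberg, Residual properties of infinite soluble groups, \textit{Proc. London Math. Soc.} (3) \textbf{7} (1957), 29--62.
\bibitem[HS18]{HS18} D. Hadwin and T. Shulman, Stability of group relations under small Hilbert-Schmidt perturbations, \textit{J. Funct. Anal.} \textbf{275} (2018), 761--792.
\bibitem[H59]{H59} P. Hall, On the finiteness of certain soluble groups, \textit{Proc. London Math. Soc.} (3) \textbf{9} (1959), 595--622.
\bibitem[I23]{I23} H. Ishikura, Free metabelian groups are permutation stable, arXiv:2301.07586.
\bibitem[LL22]{LL22} A. Levit and A. Lubotzky, Infinitely presented permutation stable groups and invariant random subgroups of metabelian groups, \textit{Ergodic Theory Dynam. Systems} \textbf{42} (2022), 2028--2063.
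\bibitem[LV22]{LV22} A. Levit and I. Vigdorovich, Characters of solvable groups, Hilbert-Schmidt stability and dense periodic measures, arXiv:2206.02268.
\bibitem[W01]{W01} B. Weiss, Monotileable amenable groups, in \textit{Topology, ergodic theory, real algebraic geometry}, Amer. Math. Soc. Transl. Ser. 2, vol. 202 (2001), 257--262.
\bibitem[Y25]{Y25} R. Yaari, Density of finitely supported invariant measures for automorphisms of compact abelian groups, arXiv:2507.14113.
\end{thebibliography}

\end{document}
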